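\documentclass{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\pn}{\partial_{\mathbf n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathsf{M}}
\DeclareMathOperator{\diag}{diag}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{prop}[Theo]{Proposition}
\newtheorem{cor}[Theo]{Corollary}
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{definition}[Theo]{Definition}
\newtheorem{remark}[Theo]{Remark}

\begin{document}

\begin{center}
\Large{On smooth solutions of SKT cross-diffusion systems\\ with any number of species}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We prove that the fully coupled Shigesada--Kawasaki--Teramoto system has global smooth solutions for data of any size, in any dimension and for any number of species, as soon as the matrix of ratios of cross-diffusion to self-diffusion has spectral radius below a constant depending only on the dimension. We also treat strong cross-diffusion when the species respond to nearly the same weighted total density, with arbitrary linear diffusion rates. No detailed balance condition is needed, and the initial data may be measures. The proof combines duality estimates, a Liouville theorem and a rescaling argument.
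\end{abstract}

\section{Introduction}

We study the large-data regularity of solutions of
\begin{align}
\label{skt1}\pa_t u_i-\Delta\Big[\Big(d_i+\sum_{j=1}^N a_{ij}u_j\Big)u_i\Big]&=u_i\Big(r_i-\sum_{j=1}^N b_{ij}u_j\Big)&&\text{in }(0,\infty)\times\Omega,\\
\label{skt2}\pn u_i&=0&&\text{on }(0,\infty)\times\pa\Omega,\\
\label{skt3}u(0,\cdot)&=u_{in}&&\text{in }\Omega,
\end{align}
for $i=1,\dots,N$. Here $\Omega\subset\R^m$ is a smooth bounded domain with outer normal $\mathbf n$, the unknowns $u_i$ are nonnegative, and the coefficients are constants with
\begin{equation}\label{param}
d_i>0,\qquad a_{ii}>0,\qquad a_{ij}\ge0,\qquad b_{ij}\ge0,\qquad r_i\in\R .
\end{equation}

For $N=2$ this is the model of Shigesada, Kawasaki and Teramoto \cite{SKT} for competing populations. An individual of species $i$ moves at random, at a rate equal to $d_i$ in an empty habitat. Crowding by its own species raises this rate through the self-diffusion coefficient $a_{ii}$. Crowding by the other species raises it through the cross-diffusion coefficients $a_{ij}$, $j\ne i$. The right-hand side describes Lotka--Volterra competition.

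Smooth solutions exist for a short time, and it is an old problem to decide when they are global. A basic case is that of \emph{weak cross-diffusion}: does a smallness condition on the ratios $a_{ij}/a_{jj}$, $i\neq j$, \emph{independent of the initial data}, guarantee global smoothness? Yagi \cite{Yagi} proved in 1993 that it does for two species in the plane. We answer the question positively for all $N$ and $m$. The same theorem covers a class of systems in which cross-diffusion is as strong as self-diffusion.

\subsection{Main Theorem}

We allow the species to be gathered into groups whose members react to crowding in nearly the same way. Groups with a single member are allowed.

\begin{definition}\label{def:adm}
Let $n\ge1$, $\kappa\ge1$ and $\eps>0$. Coefficients satisfying \eqref{param} are \textbf{$(n,\kappa,\eps)$-admissible} if $\{1,\dots,N\}$ can be partitioned into groups of at most $n$ elements such that:
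\begin{itemize}
\item[\textbf{H1}] If $i$ and $i'$ are in the same group, then $d_i\le\kappa\,d_{i'}$, and $a_{ij}\le(1+\eps)\,a_{i'j}$ for all $j$.
\item[\textbf{H2}] The following matrix, indexed by the groups, has spectral radius at most $\eps$:
\[
\Gamma_{II}=0,\qquad \Gamma_{IJ}=\max_{i\in I}\sum_{j\in J}\frac{a_{ij}}{a_{jj}}\quad(I\ne J).
\]
\end{itemize}
\end{definition}

A \emph{global classical solution} is a nonnegative $u\in C^{1,2}((0,\infty)\times\ov\Omega)^N$ satisfying \eqref{skt1}--\eqref{skt2} pointwise.

\begin{Theo}\label{main}
Let $m,n\ge1$ be integers and let $\kappa\ge1$. There exist $\alpha=\alpha(m)\in(0,1)$ and $\eps=\eps(m,n,\kappa)>0$ such that the following holds for every smooth bounded domain $\Omega\subset\R^m$, every $N\ge 1$ and all $(n,\kappa,\eps)$-admissible coefficients.

\medskip\noindent
\textbf{i)} Let $q>\max(m,2)$. For every nonnegative $u_{in}\in W^{1,q}(\Omega)^N$, problem \eqref{skt1}--\eqref{skt3} has a unique global classical solution in $C([0,\infty);W^{1,q}(\Omega)^N)$. It is smooth for $t>0$.

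\medskip\noindent
\textbf{ii)} With $\M(t)=\sup_{0\le s\le t}\|u(s)\|_{L^1(\Omega)}$, this solution satisfies, for all $t>0$,
\begin{equation}\label{smoothing}
\|u(t)\|_{C^\alpha(\ov\Omega)}\le C\,\frac{1+\M(t)}{\min(t,1)},\qquad
\|u(t)\|_{L^\infty(\Omega)}\le C\,\frac{1+\M(t)}{\min(t,1)^{m/(m+\alpha)}} .
\end{equation}
If $b_{ii}>0$ for all $i$, then also $\sup_{t\ge1}\|u(t)\|_{C^{2+\alpha}(\ov\Omega)}\le C$. The constant $C$ depends only on $\Omega$ and the coefficients.

\medskip\noindent
\textbf{iii)} If the components of $u_{in}$ are finite nonnegative measures on $\ov\Omega$, there is a global classical solution with $u(t)\to u_{in}$ weakly-$*$ as $t\to0$.
\end{Theo}

Taking groups of one species, or a single group, gives the two main cases.

\begin{cor}\label{cor}
Under \eqref{param}, conclusions i)--iii) hold in each of the following situations.

\smallskip\noindent
\textbf{a)} The matrix $(\mathbf 1_{i\ne j}\,a_{ij}/a_{jj})$ has spectral radius at most $\eps(m)$, a positive constant depending only on the dimension. This is the case if
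\[
\sum_{i\ne j}a_{ij}\le\eps(m)\,a_{jj}\qquad\text{for every }j .
\]

\noindent
\textbf{b)} We have $|a_{ij}/a_{jj}-1|\le\eps'$ for all $i,j$, where $\eps'>0$ depends only on $m$, $N$ and $\max_i d_i/\min_i d_i$. In particular, the conclusions hold for the rates $d_i+\sum_j\beta_ju_j$ with arbitrary $d_i>0$ and $\beta_j>0$.
\end{cor}

\begin{remark}
The theorem does not decide global regularity for an arbitrary matrix $(a_{ij})$. The constant $\eps$ comes from a compactness argument and is not explicit. Uniqueness is not claimed in iii).
\end{remark}

\subsection{In the literature}

Local existence and continuation criteria are due to Amann \cite{Am90,Am93}. Global weak solutions were obtained by entropy methods in \cite{CJ} for two species, and in \cite{CDJ} for $N$ species under detailed balance or weak cross-diffusion. Partial regularity of bounded weak solutions is studied in \cite{BRZ}.

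Much more is known for the triangular two-species system, where $a_{21}=0$. Hoang, Nguyen and Phan \cite{HNP} proved global smoothness in every dimension in the presence of self-diffusion. Without self-diffusion, see \cite{Tres} for weak solutions and \cite{BDD} for strong solutions in low dimension.

For the full two-species system, Kim \cite{Kim} treated $m=1$ with $d_1=d_2$, and Yagi \cite{Yagi} treated $m=2$ under an explicit weak cross-diffusion condition. Deuring \cite{Deu} allowed any dimension, with a smallness condition that depends on the data. Lou and Winkler \cite{LW} considered equal diffusion rates without self-diffusion, in convex domains with $m\le9$. Under conditions on the coefficients, boundedness or regularity can also be derived from a scalar function of $(u_1,u_2)$ obeying a maximum principle \cite{Kuf,LN}. For $N\ge3$, the equations defining such a function are in general overdetermined.

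For many species, Le obtained results in planar domains and criteria involving the mean oscillation of the solution \cite{LeBook}. He also treated systems in which all species have the same diffusion rate \cite{Le20}, so that the total density solves a scalar diffusion equation. This reduction is lost in Corollary~\ref{cor}\,b) as soon as the $d_i$ differ. For the related Maxwell--Stefan equations, Bothe \cite{Bothe} recently proved large-data global regularity for a special class of coefficients.

To our knowledge, when $N\ge3$ and $m\ge3$ no open set of coefficients was known for which \eqref{skt1}--\eqref{skt3} has global smooth solutions for all data. Both parts of Corollary~\ref{cor} provide such a set. Part a) also contains all triangular matrices with positive diagonal, since their spectral radius in a) is zero.

The proof borrows the following tools. The duality method goes back to Pierre and Schmitt \cite{PS}. We apply it to very weak solutions by regularizing the coefficient of the dual problem, as in \cite[Lemma 5.1]{Tres}. It replaces the energy inequality in De Giorgi's iteration \cite{DG}. The roots used in Section~\ref{sec:liou} are analogues of the Riemann invariants of multicomponent chromatography \cite{RAA}, whose level sets are hyperplanes as in Temple's systems \cite{Tem}. We use intrinsic cylinders in the manner of \cite{DF}, and derive the H\"older estimate from a Liouville theorem in the manner of Simon \cite{Sim}.

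\subsection{Notations}

We write $B_r$ for the ball of radius $r$ centred at $0$, and $Q_r=(-r^2,0)\times B_r$. For a vector-valued function of $x$,
\[
[v]=\max_i\,\sup_{x\ne y}\frac{|v_i(x)-v_i(y)|}{|x-y|^\alpha},
\]
where $\alpha$ is fixed in \eqref{alpha}. The letters $C$ and $c$ denote positive constants which may vary from line to line.

For $\Lambda\ge1$, let $\K(\Lambda)$ be the set of $\zeta\in C(\ov{Q_1})$, of any sign, such that
\begin{equation}\label{kolm}
\pa_t\zeta=\Delta(\lambda\zeta)\quad\text{in }\mathcal D'(Q_1)
\end{equation}
for some function $\lambda$ with values in $[1/\Lambda,\Lambda]$, measurable in $t$ and continuous in $x$. No estimate will depend on the modulus of continuity of $\lambda$. The class $\K(\Lambda)$ is stable under multiplication by real constants and under $\zeta\mapsto\zeta(r^2t,rx)$, $0<r\le1$.

\subsection{Plan of the paper}

Section~\ref{sec:dual} proves an oscillation lemma by duality. Section~\ref{sec:liou} deduces a Liouville theorem for one group of species. Section~\ref{sec:apriori} turns it into a H\"older estimate for one group, which is \emph{linear} in the influence of the other groups whatever the size of the solution. Section~\ref{sec:exist} combines these estimates to prove Theorem~\ref{main}, and Section~\ref{sec:special} proves Corollary~\ref{cor}.

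\section{Duality estimates}\label{sec:dual}

\subsection{The dual problem}

Let $\zeta\in\K(\Lambda)$, with coefficient $\lambda$. Choose smooth $\lambda^j$ with values in $[1/\Lambda,\Lambda]$ converging to $\lambda$ in $L^2(Q_1)$. Let $B=B_\rho$ with $1/2\le\rho<1$, and let $0\le f\in C_c^\infty((-1,0)\times B)$. Denote by $\psi=\psi^j$ the smooth solution of
\[
\pa_t\psi+\lambda^j\Delta\psi=-f\ \text{ in }(-1,0)\times B,\qquad\psi=0\ \text{ on }(-1,0)\times\pa B,\qquad\psi(0,\cdot)=0 .
\]
By the maximum principle, $\psi\ge0$ and $\pn\psi\le0$. Multiplying by $\Delta\psi$ and using elliptic regularity in $B$, we get
\begin{equation}\label{energy}
\sup_t\|\psi(t)\|_{H^1(B)}+\|\psi\|_{L^2(-1,0;H^2(B))}\le C(m,\Lambda)\|f\|_{L^2}.
\end{equation}
Green's formula applies to \eqref{kolm}, as one sees by mollifying in $x$ and using the continuity of $\lambda\zeta$ in $x$. For $t_0\in(-1,0)$ it gives
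\begin{equation}\label{green}
\int_{t_0}^0\!\int_Bf\zeta=\int_B\zeta(t_0)\psi(t_0)+\int_{t_0}^0\!\int_{\pa B}\lambda\zeta\,|\pn\psi|+\int_{t_0}^0\!\int_B(\lambda-\lambda^j)\,\zeta\,\Delta\psi .
\end{equation}
By \eqref{energy}, the last term tends to $0$ as $j\to\infty$.

\subsection{Gain of integrability}

\begin{lem}\label{gain}
Let $\gamma=(2m+2)/(m+2)\in(1,2)$. For $\zeta\in\K(\Lambda)$ and $1/2\le r<R\le1$,
\[
\|\zeta_+\|_{L^2(Q_r)}\le C(m,\Lambda)\,(R-r)^{-1/\gamma}\,\|\zeta_+\|_{L^\gamma(Q_R)} .
\]
\end{lem}

\begin{proof}
The conjugate exponent is $\gamma'=2+2/m$. Let $\rho\in(r,R)$ and $t_0=-\rho^2$, and take $f$ supported in $Q_\rho$ with $\|f\|_{L^2}\le1$. By \eqref{energy}, $\psi(t_0)$ is bounded in $L^{\gamma'}(B)$. By the Gagliardo--Nirenberg inequality, $\nabla\psi$ is bounded in $L^{2+4/m}(Q_\rho)$. Since $2(\gamma'-1)=2+4/m$, the trace inequality
\[
\int_{\pa B}|\nabla\psi|^{\gamma'}\le C\int_B\Big(|\nabla\psi|^{\gamma'-1}|\nabla^2\psi|+|\nabla\psi|^{\gamma'}\Big)
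\]
shows that $\pn\psi$ is bounded in $L^{\gamma'}((t_0,0)\times\pa B)$.

In the first two terms on the right of \eqref{green}, bound $\zeta$ by $\zeta_+$ and apply H\"older's inequality. Letting $j\to\infty$ and taking the supremum over $f\ge0$, we obtain
\[
\|\zeta_+\|^\gamma_{L^2(Q_r)}\le C\int_{B_\rho}\zeta_+^\gamma(-\rho^2,\cdot)+C\int_{-\rho^2}^0\int_{\pa B_\rho}\zeta_+^\gamma .
\]
It remains to integrate over $\rho\in(r,R)$.
\end{proof}

\subsection{Spreading of positivity}

We use two published results on nondivergence equations. Let $\lambda$ be smooth with values in $[1/\Lambda,\Lambda]$, let $\psi\ge0$ be smooth, and put $f=-\pa_t\psi-\lambda\Delta\psi$.
\begin{itemize}
\item \emph{Krylov's lower bound} \cite{Kry}. Suppose that $f\ge0$ in $(-2r^2,0)\times B_r$ and $|\{f\ge1\}\cap Q_r|\ge\delta|Q_r|$. Then $\psi(-2r^2,0)\ge c(m,\Lambda,\delta)\,r^2$.
\item \emph{The Harnack inequality} \cite{KS}. Suppose that $f=0$ in an open cylinder $Q$. Let $(t_1,x_1)\in Q$, and let $F\subset Q\cap\{t<t_1\}$ be compact. Then $\min_F\psi\ge c\,\psi(t_1,x_1)$, where $c$ depends only on $m$, $\Lambda$ and the geometry.
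\end{itemize}

\begin{lem}\label{spread}
Let $0<r\le1/4$ and $0<\delta<1$. There is $c_0=c_0(m,\Lambda,r,\delta)>0$ such that, for every nonnegative $\zeta\in\K(\Lambda)$ and every $t_0\in[-1/4,-3r^2]$,
\[
\Big|\Big\{\zeta<c_0\int_{B_{1/2}}\zeta(t_0)\Big\}\cap Q_r\Big|\le\delta|Q_r| .
\]
\end{lem}

\begin{proof}
Let $z>0$ be such that the open set $E=\{\zeta<z\}\cap Q_r$ has measure greater than $\delta|Q_r|$. Choose $f\in C_c^\infty(E)$ with $0\le f\le1$ and $|\{f=1\}|\ge\delta|Q_r|$, and solve the dual problem in $B=B_{3/4}$.

Krylov's bound gives $\psi(-2r^2,0)\ge c$. The Harnack inequality in $(-1,-r^2)\times B$ then gives $\psi\ge c_1$ on $[-1/4,-3r^2]\times B_{1/2}$, with $c_1=c_1(m,\Lambda,r,\delta)>0$. The boundary term in \eqref{green} is nonnegative. Letting $j\to\infty$, we find
\[
z|Q_r|\ge\iint f\zeta\ge c_1\int_{B_{1/2}}\zeta(t_0).
\]
So $c_0=c_1/(2|Q_r|)$ has the required property.
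\end{proof}

\subsection{Decay of oscillation}

\begin{lem}\label{osc}
There exist $\eta,\theta\in(0,1/4]$, depending only on $m$ and $\Lambda$, with the following property. Let $S:\ov{Q_1}\to[0,1]$ be continuous. Assume that for every $s\in[1/4,1]$ there is a function $\pi_s$ with values in $[1/\Lambda,\Lambda]$ such that
\[
\pi_s\,(S-s)\in\K(\Lambda).
\]
Then either $S\ge\eta$ on $Q_\theta$, or $S\le1-\eta$ on $Q_\theta$.
\end{lem}

\begin{proof}
\emph{First step: De Giorgi's iteration.} We claim that there is $\delta=\delta(m,\Lambda)\in(0,1)$ such that, for $0<R\le1$ and $0<h\le1/2$,
\begin{align}
\label{dg1}|\{S>1-h\}\cap Q_R|\le\delta|Q_R|&\ \Longrightarrow\ S\le1-h/2\ \text{ on }Q_{R/2},\\
\label{dg2}|\{S<1/2\}\cap Q_R|\le\delta|Q_R|&\ \Longrightarrow\ S\ge1/4\ \text{ on }Q_{R/2}.
\end{align}
By scaling we may take $R=1$. For \eqref{dg1}, set
\[
s_j=1-\frac h2-\frac h{2^{j+1}},\qquad \rho_j=\frac{1+2^{-j}}2,\qquad Y_j=\iint_{Q_{\rho_j}}\Big(\frac{(S-s_j)_+}h\Big)^\gamma .
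\]
Where $S>s_{j+1}$ we have $S-s_j\ge2^{-j-2}h$. Lemma~\ref{gain}, applied to $\pi_{s_j}(S-s_j)$, therefore gives
\[
Y_{j+1}\le2^{(j+2)(2-\gamma)}\iint_{Q_{\rho_{j+1}}}\Big(\frac{(S-s_j)_+}h\Big)^2\le C^{j+1}\,Y_j^{2/\gamma}.
\]
Since $2/\gamma>1$ and $Y_0\le\delta|Q_1|$, we get $Y_j\to0$ if $\delta$ is small. This proves \eqref{dg1}. The proof of \eqref{dg2} is the same, with $(s_j-S)_+$ and $s_j=(1+2^{-j})/4$.

\smallskip
\emph{Second step: the alternative.} If the hypothesis of \eqref{dg2} holds with $R=1/2$, then $S\ge1/4$ on $Q_{1/4}$. Otherwise there is $t_0\in(-1/4,-\delta/8)$ such that $S(t_0,\cdot)<1/2$ on a subset of $B_{1/2}$ of measure at least $\frac\delta2|B_{1/2}|$. The function $\zeta=\pi_1(1-S)$ is nonnegative, belongs to $\K(\Lambda)$, and satisfies
\[
\int_{B_{1/2}}\zeta(t_0)\ge\frac{\delta|B_{1/2}|}{4\Lambda}.
\]
Apply Lemma~\ref{spread} with $r^2=\delta/24$. Since $\{S>1-h\}\subset\{\zeta<\Lambda h\}$, the hypothesis of \eqref{dg1} holds with $R=r$ and some $h=h(m,\Lambda)\in(0,1/2]$. We take $\eta=h/2$ and $\theta=r/2$.
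\end{proof}

Let $\eta_0,\theta_0$ be the constants of Lemma~\ref{osc} for $\Lambda=4$. We define $\alpha=\alpha(m)\in(0,1)$ by
\begin{equation}\label{alpha}
(\theta_0/2)^{2\alpha}=1-\eta_0 .
\end{equation}

\section{Liouville theorems}\label{sec:liou}

In this section $\mu,\nu:(-\infty,0]\to[0,1]$ are measurable functions of time with $\mu+\nu=1$. Solutions are continuous on $(-\infty,0]\times\R^m$, and the equations hold in the sense of distributions.

\subsection{The linear system}

\begin{lem}\label{linear}
Let $\mathsf B$ be a constant matrix whose eigenvalues are real and positive. If
\[
\pa_tU=(\mu\,\mathrm{Id}+\nu\mathsf B)\Delta U\qquad\text{and}\qquad\sup_t\,[U(t)]\le1,
\]
then $U(0,\cdot)$ is constant.
\end{lem}

\begin{proof}
The matrices $\mu(t)\,\mathrm{Id}+\nu(t)\mathsf B$ commute, and $U$ grows at most polynomially in $x$. Testing with Schwartz solutions of the adjoint system gives $U(0)=G_T*U(-T)$ for every $T>0$, where
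\[
\widehat{G_T}(\xi)=\exp\big(-T|\xi|^2((1-\bar\nu)\,\mathrm{Id}+\bar\nu\mathsf B)\big),\qquad\bar\nu=\frac1T\int_{-T}^0\nu .
\]
As functions of $\sqrt T\xi$, these symbols are bounded in the Schwartz class, uniformly in $\bar\nu\in[0,1]$. Since $\int\nabla G_T=0$, we get
\[
\|\nabla U(0)\|_{L^\infty}\le C\int|\nabla G_T(x)|\,|x|^\alpha\,dx\le C\,T^{(\alpha-1)/2}.
\]
Let $T\to\infty$.
\end{proof}

\subsection{The nonlinear system}

\begin{prop}\label{liou}
Let $0\le d_1\le\dots\le d_n$. Let $v=(v_1,\dots,v_n)$ be nonnegative, with $\sup_t\,[v(t)]\le1$ and
\begin{equation}\label{limit}
\pa_tv_i=\Delta\big[(\mu+\nu(d_i+\sigma))\,v_i\big],\qquad\sigma=\sum_{j=1}^nv_j .
\end{equation}
Then $v(0,\cdot)$ is constant.
\end{prop}

\begin{proof}
\emph{First step: a family of scalar equations.} Let $\mathsf s_1\le\dots\le\mathsf s_n$ be the eigenvalues of the symmetric matrix $(d_i\delta_{ij}+\sqrt{v_iv_j})$. They are continuous functions of $(t,x)$. By interlacing and by taking the trace,
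\begin{equation}\label{interlace}
d_1\le\mathsf s_1\le d_2\le\dots\le d_n\le\mathsf s_n,\qquad\sigma=\sum_{k}(\mathsf s_k-d_k),\qquad\sigma\le\mathsf s_n\le\sigma+d_n .
\end{equation}
For a constant $s\notin\{d_1,\dots,d_n\}$, the formula for the determinant of a rank-one perturbation gives
\[
z_s:=1+\sum_j\frac{v_j}{d_j-s}=\prod_k\frac{\mathsf s_k-s}{d_k-s}.
\]
Put $\lambda_s=\mu+\nu(s+\sigma)$. Divide the $i$-th equation of \eqref{limit} by $d_i-s$ and sum over $i$. We obtain
\[
\pa_tz_s=\Delta\big[\lambda_s(z_s-1)+\nu\sigma\big]=\Delta(\lambda_sz_s),
\]
because $\lambda_s-\nu\sigma$ does not depend on $x$. By continuity in $s$, it follows that
\begin{equation}\label{family}
\pa_tP_s=\Delta(\lambda_sP_s),\qquad P_s=\prod_{k=1}^n(\mathsf s_k-s),\qquad\text{for every }s\in\R .
\end{equation}

\smallskip
\emph{Second step: a bound on large cylinders.} For $R,M>0$, define
\[
Q(R,M)=\Big\{t\le0:\int_t^0(\mu+\nu M)\le R^2\Big\}\times\ov{B_R}.
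\]
We have $\pa_t\sigma=\Delta w$, where $w=\mu\sigma+\nu(\sigma^2+\sum_id_iv_i)$. Let $M\ge d_n$. At any time when $\sigma\le M$ on $B_R$,
\[
|w(t,x)-w(t,0)|\le C(\mu+\nu M)R^\alpha\qquad(x\in B_R).
\]
Let $\varphi\in C_c^\infty(B_R)$ be nonnegative, with $\int\varphi=1$ and $\int|\Delta\varphi|\le CR^{-2}$. At such times,
\[
\Big|\frac d{dt}\int\varphi\,\sigma\Big|\le C(\mu+\nu M)R^{\alpha-2}.
\]
Consequently, going backwards from $t=0$ in $Q(R,M)$, we have $\sigma\le\sigma(0,0)+C_1R^\alpha$ for as long as $\sigma\le M$ on $B_R$. Here $C_1=C_1(m,n)$. Take $M_0=(C_1+1)R^\alpha$, with $R^\alpha>\sigma(0,0)+d_n$. By continuity and \eqref{interlace},
\begin{equation}\label{start}
0\le\mathsf s_n\le M_0\quad\text{on }Q(R,M_0).
\end{equation}

\smallskip
\emph{Third step: $v$ is bounded.} Put $K=8d_n+1$, and suppose that
\begin{equation}\label{induct}
M-\omega\le\mathsf s_n\le M\ \text{ on }Q(R,M),\qquad K\le\omega\le M .
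\end{equation}
Let $s\in[M-3\omega/4,M]$, so that $s\ge M/4>2d_n$. By \eqref{interlace},
\[
\pi_s:=\prod_{k<n}\frac{s-\mathsf s_k}{s-d_k}\in\Big[\frac{s-d_n}{s-d_1},1\Big]\subset\Big[\frac12,1\Big].
\]
The function $\pi_s(\mathsf s_n-s)$ is a constant multiple of $P_s$. The bi-Lipschitz change of variables
\[
t'=-R^{-2}\int_t^0(\mu+\nu M),\qquad x'=x/R
\]
maps $Q(R,M)$ onto $\ov{Q_1}$. It replaces $\lambda_s$ in \eqref{family} by $\lambda_s/(\mu+\nu M)$, which lies in $[1/4,2]$.

Lemma~\ref{osc} thus applies to $S=1-(M-\mathsf s_n)/\omega$ with $\Lambda=4$. On $Q(\theta_0R,M)$, the function $\mathsf s_n$ takes its values in an interval $[M'-\omega',M']\subset[M-\omega,M]$ with $\omega'=(1-\eta_0)\omega$. Since $M'\ge M/2$, we have $Q(\theta_0R/2,M')\subset Q(\theta_0R,M)$. So \eqref{induct} holds for $(\theta_0R/2,M',\omega')$, provided $\omega'\ge K$.

Start from \eqref{start}, with $R$ large and $\omega_0=M_0$. By \eqref{alpha}, the successive triples $(R_j,M_j,\omega_j)$ satisfy
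\[
\omega_j=(C_1+1)\,R^\alpha\,(R_j/R)^{2\alpha}.
\]
Stop at the first $j$ with $\omega_j<K$. Then $\omega_j\ge K/2$, so $R_j\ge c\sqrt R$. Moreover $M_j\le\mathsf s_n(0,0)+K$. As $R\to\infty$ the cylinders $Q(R_j,M_j)$ therefore exhaust $(-\infty,0]\times\R^m$, and $\mathsf s_n\le\mathsf s_n(0,0)+K$ everywhere.

\smallskip
\emph{Fourth step: the eigenvalues are constant.} We use downward induction on $k$. Suppose that $\mathsf s_{k+1},\dots,\mathsf s_n$ are constant, an empty assumption if $k=n$. Dividing \eqref{family} by these constant factors, we see that $\prod_{j\le k}(\mathsf s_j-s)$ solves the equation in \eqref{family} for all but finitely many $s$. By continuity it does so for all $s$.

Let $M=\sup\mathsf s_k$, and suppose that $\omega=M-\inf\mathsf s_k>0$. For $s\in[M-3\omega/4,M]$ we have $s\ge d_k+\omega/4$. Hence
\[
\prod_{j<k}(s-\mathsf s_j)\ge(\omega/4)^{k-1},\qquad\lambda_s\ge\min(1,\omega/4),
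\]
and both functions are bounded by the third step. Lemma~\ref{osc} therefore applies to $1-(M-\mathsf s_k)/\omega$ on every cylinder $Q_R$, with $\Lambda$ independent of $R$. Letting $R\to\infty$ gives $\omega\le(1-\eta)\omega$, a contradiction.

All the $\mathsf s_k$ are thus constant, and so is $\sigma$ by \eqref{interlace}. If $\sigma=0$, then $v=0$. Otherwise we conclude by Lemma~\ref{linear} with $\mathsf B=\diag(d_i+\sigma)$.
\end{proof}

\section{\emph{A priori} estimate}\label{sec:apriori}

We consider one group of $n$ species, and regard the influence of the other groups as given. Let $v_i\ge0$, $g_i\ge0$ and $h_i$ be smooth functions on $[0,T]\times\ov\Omega$ such that
\begin{equation}\label{block}
\pa_tv_i=\Delta(p_iv_i)+h_iv_i,\qquad p_i=d_i+g_i+\sum_{j=1}^na_{ij}v_j,\qquad\pn(p_iv_i)=0\ \text{ on }\pa\Omega .
\end{equation}
We use the weighted quantities
\[
\langle v\rangle=\sup_{0<t\le T}t\,[v(t)],\qquad\|v\|_*=\sup_{0<t\le T}t\,\max_i\|v_i(t)\|_{L^\infty(\Omega)} .
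\]

\begin{prop}\label{apriori}
There are $\eps_*>0$ and $C_*\ge1$, depending only on $m$, $n$ and $\kappa$, with the following property. If
\begin{equation}\label{near}
0<d_i\le\kappa\,d_j,\qquad|a_{ij}-1|\le\eps_*,\qquad g_i\le(1+\eps_*)\,g_j\qquad\text{for all }i,j,
\end{equation}
then every solution of \eqref{block} satisfies
\begin{equation}\label{key}
\langle v\rangle\le C_*\langle g\rangle+C_\Omega\big(1+\|v\|_*+\|h\|_*\big),
\end{equation}
where $C_\Omega$ depends only on $\Omega$, $n$ and $\kappa$.
\end{prop}

\begin{proof}
Suppose not. Then for each $k\ge2$ there is a domain $\Omega_k$ for which, with $\eps_*=1/k$ and $C_*=k$, no constant $C_\Omega$ works. Choose $C_k\ge k$ so large that, after any dilation by a factor at least $(C_k/2)^{1/\alpha}$, the domain $\Omega_k$ coincides within distance $k$ of each boundary point with one side of a graph of slope at most $1/k$. Take a solution for which \eqref{key} fails with $C_\Omega=C_k$. We mostly omit the index $k$, and we pass to subsequences freely.

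\smallskip
\emph{First step: rescaling.} Put $H=\langle v\rangle$, so that $C_k\le H<\infty$. Choose an index $i_0$, a time $t_k$, and points $x_k,y_k\in\Omega_k$ at distance $r>0$ such that
\[
t_k\,|v_{i_0}(t_k,x_k)-v_{i_0}(t_k,y_k)|\ge\tfrac12Hr^\alpha .
\]
Then $r^\alpha\le2\|v\|_*/H\le2/C_k\le1$. Let $\omega=2Hr^\alpha/t_k$. Restrict the solution to the times $[t_k/2,t_k]$, and take $(x-x_k)/r$ and $\omega(t-t_k)/r^2$ as new variables. Divide $v$, $g$ and $d$ by $\omega$, and multiply $h$ by $r^2/\omega$.

These operations preserve \eqref{block} and \eqref{near}. The new time interval ends at $0$ and has length $Hr^{\alpha-2}\ge k$. On it,
\begin{equation}\label{norm}
[v(t)]\le1,\qquad[g(t)]\le\frac1k,\qquad|h_i|\le\frac1k,\qquad|v_{i_0}(0,e_k)-v_{i_0}(0,0)|\ge\frac14,
\end{equation}
where $|e_k|=1$. The rescaled domains $D_k$ converge to a set $D$ which is $\R^m$ or a half-space. In the second case their boundaries converge locally in $C^1$.

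\smallskip
\emph{Second step: change of time.} Let $\sigma=\sum_iv_i$ and $d_*=\min_id_i$. Define a new time $\tau$, equal to $0$ at $t=0$, by
\[
d\tau=\ell\,dt,\qquad\ell(t)=1+d_*+g_1(t,0)+\sigma(t,0).
\]
Since $\ell\ge1$, the range of $\tau$ contains $[-k,0]$. Write $v^0=v(\tau,0)$, $g^0=g(\tau,0)$ and $V=v-v^0$. Let $F_i(v)=(d_i+\sum_ja_{ij}v_j)v_i$. Subtracting from $p_iv_i$ its value at $x=0$, we obtain
\begin{equation}\label{eqW}
\pa_\tau v_i=\Delta W_i+\frac{h_iv_i}\ell,\qquad
W_i=\frac{g_i^0}\ell V_i+\frac{F_i(v)-F_i(v^0)}\ell+\frac{(g_i-g_i^0)\,v_i}\ell ,
\end{equation}
with $\pn W_i=0$. Here
\begin{equation}\label{expand}
F_i(v)-F_i(v^0)=\Big(d_i+\sum_ja_{ij}v_j^0\Big)V_i+(v_i^0+V_i)\sum_ja_{ij}V_j .
\end{equation}
By \eqref{near} and \eqref{norm}, we have $|V_i|\le|x|^\alpha$, $v_i/\ell\le1+|x|^\alpha$ and $|W_i|\le C(1+|x|^{2\alpha})$, uniformly in $k$ and $\tau$. Moreover, the quantities
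\[
h_iv_i/\ell,\qquad(g_i-g_i^0)\,v_i/\ell,\qquad(g_i^0-g_1^0)/\ell
\]
tend to $0$ locally uniformly.

For $\varphi\in C_c^\infty(D)$ and $k$ large, \eqref{eqW} gives $|\frac d{d\tau}\int\varphi\,v_i|\le C_\varphi$. Together with $[v]\le1$, this shows that the functions $v-v(0,0)$ are locally equicontinuous in $(\tau,x)$, up to the boundary, and that
\begin{equation}\label{lineargrowth}
|v(\tau,0)-v(0,0)|\le C(1+|\tau|).
\end{equation}
They therefore converge locally uniformly to a continuous function $U$ on $(-\infty,0]\times\ov D$ with $[U(\tau)]\le1$. By \eqref{norm}, $U(0,\cdot)$ is not constant.

For every $\varphi\in C_c^\infty(\R^m)$ we have
\[
\int_{D_k}\varphi\,\Delta W_i=\int_{D_k}W_i\,\Delta\varphi-\int_{\pa D_k}W_i\,\pn\varphi .
\]
If $D$ is a half-space and $\varphi$ is even with respect to $\pa D$, the last term tends to $0$. So the limit equations found below hold in all of $\R^m$ for the even extension of $U$, which still satisfies $[U(\tau)]\le1$. From now on $U$ denotes this extension. Let $\mu\ge0$ be the weak-$*$ limit of $g_1^0/\ell$.

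\smallskip
\emph{Third step: the case where $L_k=d_*+\sigma(0,0)$ is bounded.} By \eqref{near}, all the $d_i$ converge to finite nonnegative limits. Also $v$ converges to a nonnegative function, which differs from $U$ by a constant. We keep the same names for these limits. Let $\nu\ge0$ be the weak-$*$ limit of $1/\ell$. Passing to the limit in \eqref{eqW}, we obtain \eqref{limit}, with
\[
\mu+\nu\,\big(1+d_*+\sigma(\tau,0)\big)=1 .
\]
By \eqref{lineargrowth}, $c/(1+|\tau|)\le\mu+\nu\le1$. Thus $\tau\mapsto-\int_\tau^0(\mu+\nu)$ is a locally bi-Lipschitz bijection of $(-\infty,0]$. After this change of time we have $\mu+\nu=1$. Proposition~\ref{liou} then says that $U(0,\cdot)$ is constant, a contradiction.

\smallskip
\emph{Fourth step: the case where $L_k\to\infty$.} By \eqref{near} and \eqref{lineargrowth}, we have $d_i/L_k\to\bar d_i$, and $v_i^0/L_k\to\bar v_i$ locally uniformly in $\tau$. The limits are nonnegative constants, and $\bar\sigma=\sum_i\bar v_i$ satisfies $\min_i\bar d_i+\bar\sigma=1$.

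Since $(g_1^0+L_k)/\ell\to1$ locally uniformly, $L_k/\ell$ converges weakly-$*$ on bounded intervals to $\nu=1-\mu\ge0$. By \eqref{eqW} and \eqref{expand},
\[
\pa_\tau U=(\mu\,\mathrm{Id}+\nu\mathsf B)\Delta U,\qquad\mathsf B_{ij}=(\bar d_i+\bar\sigma)\,\delta_{ij}+\bar v_i .
\]
The matrix $\mathsf B$ has the same characteristic polynomial as the symmetric matrix with entries $(\bar d_i+\bar\sigma)\delta_{ij}+\sqrt{\bar v_i\bar v_j}$. Its eigenvalues are therefore real and at least $1$. Lemma~\ref{linear} says that $U(0,\cdot)$ is constant, again a contradiction.
\end{proof}

\section{Proof of Existence}\label{sec:exist}

Choose $\eps_*$ and $C_*$ so that Proposition~\ref{apriori} holds for all group sizes up to $n$. We prove Theorem~\ref{main} with
\[
\eps=\min\big(\eps_*,\,1/(2C_*)\big).
\]
Replacing $u_j$ by $a_{jj}u_j$, we may assume that $a_{jj}=1$ for all $j$. This does not affect \textbf{H1} or \textbf{H2}.

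\begin{proof}[Proof of i) and ii)]
\emph{First step: the local solution.} Put
\[
p_i=d_i+\sum_ja_{ij}u_j,\qquad w_i=p_iu_i,\qquad h_i=r_i-\sum_jb_{ij}u_j,\qquad f_i=h_iu_i .
\]
The system reads $\pa_tu=\operatorname{div}(A(u)\nabla u)+f$, where
\[
A(u)=\frac{\pa w}{\pa u}=\diag(p)+\diag(u)\,(a_{ij}).
\]
For $u\ge0$, this matrix has the same spectrum as $\diag(p)+(a_{ij})\diag(u)$. This follows by similarity when all $u_i>0$, and by continuity otherwise. By Gershgorin's theorem, the eigenvalues have real part at least $\min_id_i>0$.

Under this spectral condition, Amann's theorem \cite{Am90,Am93} gives a unique maximal solution
\[
u\in C([0,T^*);W^{1,q}(\Omega)^N)\cap C^\infty((0,T^*)\times\ov\Omega)^N .
\]
It is nonnegative, and if $T^*<\infty$ then $\|u(t)\|_{W^{1,q}}$ is unbounded as $t\to T^*$. Integrating \eqref{skt1} over $\Omega$, we get
\begin{equation}\label{mass}
\frac d{dt}\int_\Omega u_i\le r_i\int_\Omega u_i-\frac{b_{ii}}{|\Omega|}\Big(\int_\Omega u_i\Big)^2 .
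\end{equation}
In particular $\M(t)\le e^{Ct}\M(0)$.

\smallskip
\emph{Second step: the H\"older bound.} Let $0<t_0<t_0+T<T^*$ with $T\le1$. We use the notation of Section~\ref{sec:apriori}, with time measured from $t_0$. For a group $I$, the functions $(u_i)_{i\in I}$ solve \eqref{block} with
\[
g_i=\sum_{j\notin I}a_{ij}u_j .
\]
Hypothesis \textbf{H1} implies \eqref{near}. Indeed, for $i,j\in I$, comparing rows $i$ and $j$ gives $(1+\eps)^{-1}\le a_{ij}\le1+\eps$ and $g_i\le(1+\eps)g_j$.

Let $H_I=\langle(u_i)_{i\in I}\rangle$, which is finite. We have $\langle g\rangle\le\sum_J\Gamma_{IJ}H_J$ and $\|h\|_*\le C(1+\|u\|_*)$. Proposition~\ref{apriori} gives
\[
H_I\le C_*\sum_J\Gamma_{IJ}H_J+C\big(1+\|u\|_*\big)\qquad\text{for every group }I .
\]
By \textbf{H2}, the matrix $C_*\Gamma$ has spectral radius at most $1/2$. Hence $(\mathrm{Id}-C_*\Gamma)^{-1}=\sum_{k\ge0}(C_*\Gamma)^k$ exists and has nonnegative entries. It follows that
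\begin{equation}\label{closed}
\langle u\rangle\le C\big(1+\|u\|_*\big).
\end{equation}
Averaging over $\Omega\cap B(x,\rho)$ gives, for $0<\rho\le1$,
\begin{equation}\label{interp}
\|u(t)\|_{L^\infty}\le\rho^\alpha[u(t)]+C\rho^{-m}\|u(t)\|_{L^1}.
\end{equation}
Inserting this in \eqref{closed} with $\rho$ small, we obtain $\langle u\rangle\le C(1+\M(t_0+T))$. Take $t_0=t-1$ if $t>1$, and let $t_0\to0$ otherwise. This yields
\[
[u(t)]\le C\,\frac{1+\M(t)}{\min(t,1)}\qquad(0<t<T^*).
\]
Using \eqref{interp} with $\rho=\min(t,1)^{1/(m+\alpha)}$, we get both estimates in \eqref{smoothing} on $(0,T^*)$.

\smallskip
\emph{Third step: higher regularity.} Consider a time interval on which $u$ is bounded in $C^\alpha(\ov\Omega)$. Given $x\in\ov\Omega$ and a small $\rho>0$, test the equation with a bump function supported in a ball of radius $c\rho$ contained in $\Omega\cap B(x,\rho)$. This gives
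\[
|u(t,x)-u(t',x)|\le C\big(\rho^\alpha+|t-t'|\,\rho^{\alpha-2}\big).
\]
Taking $\rho=|t-t'|^{1/2}$, we see that $u$ is bounded in the parabolic H\"older space $C^{\alpha/2,\alpha}$.

Now $w$ solves the linear system
\[
\pa_tw-A(u)\Delta w=A(u)f,\qquad\pn w=0,
\]
whose coefficients and right-hand side are bounded in $C^{\alpha/2,\alpha}$. By the first step, this system is uniformly parabolic in the sense of Petrovskii. The Neumann condition is complementing. Indeed, if $\operatorname{Re}z\ge0$ and $(z,\xi)\ne0$, the spectrum of $|\xi|^2+zA^{-1}$ avoids $(-\infty,0]$, so its principal square root exists and is invertible.

For such systems, the Schauder estimate \cite[Chapter VII, Theorem 10.1]{LSU} bounds the $C^{1+\alpha/2,2+\alpha}$ norm of a solution vanishing near the initial time by the $C^{\alpha/2,\alpha}$ norm of the right-hand side. We apply it to $w$ multiplied by a cut-off function of time. Since $\nabla u=A(u)^{-1}\nabla w$ and $\pa_tu=A(u)^{-1}\pa_tw$, we obtain a bound for $u$ in $C^{1+\alpha/2,2+\alpha}$ away from the left end of the interval.

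If $T^*$ were finite, this and \eqref{smoothing} would bound $\|u(t)\|_{W^{1,q}}$ near $T^*$. So $T^*=\infty$, which proves i).

If all $b_{ii}$ are positive, \eqref{mass} bounds $\|u(t)\|_{L^1}$ for $t\ge1/2$ independently of the data. We apply \eqref{smoothing} with initial time $1/2$, and then the Schauder bound on $[t-1/4,t]$ for $t\ge1$. This completes the proof of ii).
\end{proof}

\begin{proof}[Proof of iii)]
Approximate $u_{in}$ weakly-$*$ by smooth nonnegative data of bounded mass, and let $u^k$ be the solutions given by i). By \eqref{smoothing}, \eqref{mass} and the third step above, they are bounded in $C^{1+\alpha/2,2+\alpha}([t_1,t_2]\times\ov\Omega)$ whenever $0<t_1<t_2$. A subsequence therefore converges to a global classical solution $u$.

Let $\varphi\in C^2(\ov\Omega)$ with $\pn\varphi=0$. For $t\le1$, \eqref{smoothing} gives
\[
\Big|\frac d{dt}\int_\Omega\varphi\,u_i^k\Big|\le C_\varphi\big(1+\|u^k(t)\|_{L^\infty}\big)\|u^k(t)\|_{L^1}\le C\,t^{-m/(m+\alpha)} .
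\]
The right-hand side is integrable at $0$ and independent of $k$. Hence $\int\varphi\,u_i(t)\to\int\varphi\,du_{in,i}$ as $t\to0$. Such functions $\varphi$ are dense in $C(\ov\Omega)$ and the mass is bounded, so $u(t)\to u_{in}$ weakly-$*$.
\end{proof}

\section{Special cases}\label{sec:special}

\subsection{Weak cross-diffusion}

\begin{proof}[Proof of Corollary \ref{cor}\,a)]
Take groups of one species, so that $n=\kappa=1$ and \textbf{H1} is automatic. Then $\Gamma_{ij}=\mathbf 1_{i\ne j}\,a_{ij}/a_{jj}$, and Theorem~\ref{main} applies with $\eps(m)=\eps(m,1,1)$. The last assertion holds because the spectral radius of a nonnegative matrix is at most its largest column sum.
\end{proof}

The condition restricts only feedback loops, so individual coefficients may be large. For example, suppose that each species $i$ reacts only to itself and to species $i+1$, with indices taken modulo $N$. The condition then reads $\prod_ia_{i,i+1}\le\eps(m)^N\prod_ia_{ii}$.

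\subsection{Response to a total density}

\begin{proof}[Proof of Corollary \ref{cor}\,b)]
Take a single group, with $n=N$ and $\kappa=\max_id_i/\min_id_i$. Then $\Gamma=0$, so \textbf{H2} holds. Hypothesis \textbf{H1} holds as soon as $\eps'\in(0,1)$ satisfies $(1+\eps')/(1-\eps')\le1+\eps(m,N,\kappa)$.
\end{proof}

\end{document}
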